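\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\VA}{\mathrm{VA}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\sfs}{\mathsf{s}}

\title[A local criterion for linearity]{A local criterion for the linearity of Artin groups and applications to affine virtual Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
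We prove that an Artin group is linear whenever its irreducible free of infinity standard parabolic subgroups are of type $A_n$, $B_n$, $I_2(m)$, $\widetilde A_n$ or $\widetilde C_n$. Moreover, each product of two standard parabolic subgroups of such a group is the zero set of a matrix coefficient. We deduce that the virtual Artin groups of types $B_n$, $I_2(m)$, $\widetilde A_n$ and $\widetilde C_n$ are linear.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Bigelow \cite{Bi} and Krammer \cite{Kr} proved that braid groups are linear, and Cohen--Wales \cite{CW} and Digne \cite{Di1} extended this to all Artin groups of spherical type. The groups of types $\widetilde A_n$ and $\widetilde C_n$ are linear because they embed in braid groups \cite{Al,KP}. Right-angled Artin groups are linear, as are graph products of finitely many complex linear groups \cite{Hu,BN}. For general Artin groups the question is open.

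A Coxeter graph is \emph{free of infinity} if none of its labels is $\infty$. A principle of Godelle and Paris \cite{GP} says that an Artin group should be understood once its free of infinity standard parabolic subgroups are. It has been applied to the virtual Artin groups of Bellingeri, Paris and Thiel, for instance to solve their word problem in spherical and affine type \cite{BPT}, see also \cite{GGP}. In these applications, parabolic subgroups of affine type cannot be avoided. Linearity does not fit this principle in any formal way, since amalgams of linear groups need not be linear.

Call a finite Coxeter graph \emph{admissible} if each of its connected free of infinity full subgraphs has one of the types
\begin{equation}\label{types}
A_n,\qquad B_n,\qquad I_2(m),\qquad \widetilde A_n\ (n\geq 2),\qquad \widetilde C_n\ (n\geq 2).
\end{equation}
Our main result, Theorem~\ref{main}, says that the Artin group of an admissible graph is linear over $\bbC$. In Theorem~\ref{virtual}, we deduce linearity of the virtual Artin groups of types $B_n$, $I_2(m)$, $\widetilde A_n$ and $\widetilde C_n$. The proof has three steps.

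The first step replaces linearity by a property which passes through amalgams. We ask that each product of two standard parabolic subgroups be cut out by a bi-invariant matrix coefficient. Conjugating one generator by a transvection with a transcendental parameter reduces this to free of infinity subgraphs. Such deformations go back to Shalen \cite{Sh}, see \cite{DT,Wi} for recent uses. The price is that the local matrix coefficients have to be defined on the whole Artin group.

The second step constructs them. We attach $R$-matrices to those roots which are congruent, modulo an integer, to roots of the given subgraph. This is modelled on the way Haglund and Wise label the walls of a Coxeter group \cite{HW}. For it to work, we need a faithful unitary representation of the Artin group of type $\widetilde A_{n-1}$ in which all $n$ generators act by one and the same $R$-matrix. We obtain it from Jackson and Kerler's model \cite{JK} of the Lawrence--Krammer--Bigelow representation, by a version of the passage from open to periodic spin chains in \cite{MS}.

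The last step determines the zeros of the resulting functions. In affine type, this uses endomorphisms of the pure Artin group induced by contractions of Euclidean space.

We do not settle the linearity problem for all Artin groups. The reduction in the first step holds for every Coxeter graph, but we have suitable $R$-matrices only for the types in \eqref{types}.

{\bf Outline of the article.} Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:red} contains the reduction step. In Section~\ref{sec:YB}, we study Yang--Baxter systems in affine type $A$. We prove the main theorem in Section~\ref{sec:main} and apply it to virtual Artin groups in Section~\ref{sec:virtual}.

\section{Artin groups and representative functions}\label{sec:prelim}

\subsection{Artin groups}
Let $\Gamma$ be a Coxeter graph with finite vertex set $S$ and labels $m_{st}$. We write $A=A[\Gamma]$ for its Artin group, with generators $\sigma_s$, and $W$ for its Coxeter group. The projection $A\to W$ is denoted by $g\mapsto\bar g$ and its kernel by $P$. For $J\subseteq S$, the subgroups $A_J$ and $W_J$ generated by $J$ are the Artin and Coxeter groups of the full subgraph on $J$, see \cite{vdL}. Put $P_J=P\cap A_J$.

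Let $\Phi$ be the root system, with simple roots $\alpha_s$ and $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st})$. The root system $\Phi_J$ of $W_J$ consists of the roots in the span of the $\alpha_s$, $s\in J$.

\subsection{Representative functions}
A function $f\colon A\to\bbC$ is \emph{representative} if its right translates span a finite dimensional space. Such functions form an algebra. For $L,L'\subseteq S$, let $\F(L,L')$ be the space of representative functions $f$ with
\[
f(1)=0,\qquad f(agb)=f(g)\quad\text{for all } a\in A_L,\ g\in A,\ b\in A_{L'}.
\]
We will use two elementary observations.

\begin{lemma}\label{basic}
\begin{enumerate}
\item For $f\in\F(L,L')$, there are a finite dimensional representation $\rho$ of $A$, an $A_L$-fixed covector $\lambda$ and an $A_{L'}$-fixed vector $\mu$ such that $f(g)=\lambda\rho(g)\mu$.
\item The common zero set of $f_1,\dots,f_k\in\F(L,L')$ is the zero set of a single element of $\F(L,L')$.
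\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $A$ act on the span of the right translates of $f$. Take $\mu=f$ and let $\lambda$ be evaluation at $1$. For (2), take $\sum_i\tau^if_i$, with $\tau$ transcendental over the countable field generated by the values of the $f_i$.
\end{proof}

\begin{definition}
A subset $J\subseteq S$ is \emph{detected} if, for all $L,L'\subseteq S$, some $f\in\F(L,L')$ has no zero on $A_J\setminus A_{J\cap L}A_{J\cap L'}$.
\end{definition}

The corresponding property of Coxeter groups always holds.

\begin{lemma}\label{coxeter}
There is $f\in\F(L,L')$ such that, for all $J\subseteq S$ and $g\in A_J$, the equality $f(g)=0$ implies $\bar g\in W_{J\cap L}W_{J\cap L'}$.
\end{lemma}

\begin{proof}
Adjoin to the span of the roots a vector $\mu$, with $(\mu,\alpha_s)=0$ for $s\in L'$ and $(\mu,\alpha_s)=1$ otherwise. Then $W$ acts on the enlarged space by the reflections in the $\alpha_s$. Write $\mu-\bar g\mu=\sum_sc_s\alpha_s$ and put $f(g)=\sum_{s\notin L}c_s$. Clearly $f\in\F(L,L')$.

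Let $g\in A_J$ and suppose that the shortest element $w$ of $W_{J\cap L}\bar gW_{J\cap L'}$ is not $1$. It has no left descent in $L$ and no right descent in $L'$. For a reduced expression $w=s_1\cdots s_l$, we have
\[
\mu-w\mu=\sum_i(\mu,\alpha_{s_i})\,s_1\cdots s_{i-1}\alpha_{s_i}.
\]
All roots in this sum are positive. The last one has coefficient $1$, and it is not in $\Phi_L$ because $w^{-1}$ makes it negative. Thus $f(g)>0$.
\end{proof}

\section{Reduction to free of infinity subgraphs}\label{sec:red}

\begin{proposition}\label{bending}
Let $s,t\in J\subseteq S$ with $m_{st}=\infty$. If $J_1=J\setminus\{t\}$ and $J_2=J\setminus\{s\}$ are detected, then so is $J$.
\end{proposition}

\begin{proof}
Fix $L,L'$ and put $M=S\setminus\{s,t\}$ and $J_0=J\cap M$. For each of the four pairs $(X,Y)=(L,L'),(L,M),(M,L'),(M,M)$, Lemma~\ref{basic}(2) gives $f_{X,Y}\in\F(X,Y)$ without zeros on $A_{J_i}\setminus A_{J_i\cap X}A_{J_i\cap Y}$, for both $i=1,2$. Realise these functions, in this order, by triples $(\rho_j,\lambda_j,\mu_j)$ as in Lemma~\ref{basic}(1). In $\rho=\bigoplus_{j=1}^4\rho_j$, put
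\[
\lambda=\lambda_1+\lambda_2,\qquad \xi=\lambda_3+\lambda_4,\qquad
\mu=\mu_1+\mu_3,\qquad \eta=\mu_2+\mu_4.
\]
Then $\lambda\rho\mu$, $\lambda\rho\eta$, $\xi\rho\mu$ and $\xi\rho\eta$ are our four functions. In particular, $\lambda\mu=\lambda\eta=\xi\mu=\xi\eta=0$.

Let $\tau$ be transcendental over a countable field over which all these data are defined, and put $u=1+\tau\eta\xi$. Then $u^{-1}=1-\tau\eta\xi$, $\lambda u=\lambda$ and $u\mu=\mu$. Moreover, $u$ commutes with $\rho(A_M)$. Since no defining relation involves both $\sigma_s$ and $\sigma_t$, there is a representation $\rho'$ of $A$ which equals $\rho$ on $A_{S\setminus\{t\}}$ and $u\rho u^{-1}$ on $A_{S\setminus\{s\}}$. The function $f=\lambda\rho'\mu$ belongs to $\F(L,L')$.

Let $g\in A_J\setminus A_{J\cap L}A_{J\cap L'}$. Choose an element $h_0\cdots h_k$ of $A_{J\cap L}\,g\,A_{J\cap L'}$, with all $h_j\in A_{J_1}\cup A_{J_2}$ and $k$ minimal. If $k=0$, then $f(g)=f_{L,L'}(h_0)\neq0$.

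Suppose $k\geq1$. By minimality, the $h_j$ lie alternately in $A_{J_1}\setminus A_{J_0}$ and $A_{J_2}\setminus A_{J_0}$. Also, $h_0\notin A_{J\cap L}A_{J_0}$ and $h_k\notin A_{J_0}A_{J\cap L'}$. Now
\[
f(g)=\lambda\rho(h_0)u^{\pm1}\rho(h_1)u^{\mp1}\cdots\rho(h_k)\mu
\]
is a polynomial in $\tau$, in which the coefficient of $\tau^k$ is
\[
\pm f_{L,M}(h_0)\,f_{M,M}(h_1)\cdots f_{M,M}(h_{k-1})\,f_{M,L'}(h_k).
\]
No factor vanishes, so $f(g)\neq0$.
\end{proof}

\section{Yang--Baxter systems}\label{sec:YB}

\subsection{Holonomy}
In this subsection, assume that $m_{st}\in\{2,3\}$ for all $s\neq t$.

\begin{definition}
A \emph{Yang--Baxter system} is a map $\zeta$ from $\Phi$ to a group such that, for $\alpha=w\alpha_s$ and $\beta=w\alpha_t$ with $w\in W$,
\begin{align*}
\zeta(\alpha)\zeta(\beta)&=\zeta(\beta)\zeta(\alpha)&&\text{if }m_{st}=2,\\
\zeta(\alpha)\zeta(\alpha+\beta)\zeta(\beta)&=\zeta(\beta)\zeta(\alpha+\beta)\zeta(\alpha)&&\text{if }m_{st}=3.
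\end{align*}
\end{definition}

These are the defining relations of the pure virtual Artin group \cite[Theorem 2.6]{BPT}. The \emph{root sequence} of a word $\sigma_{s_1}^{\epsilon_1}\cdots\sigma_{s_l}^{\epsilon_l}$, with $\epsilon_i=\pm1$, is given by $\gamma_i=s_1\cdots s_{i-1}\alpha_{s_i}$. The \emph{holonomy} of the word is
\[
\zeta(\epsilon_1\gamma_1)^{\epsilon_1}\cdots\zeta(\epsilon_l\gamma_l)^{\epsilon_l}.
\]
It is unchanged by cancellations and braid relations, so it defines a function $\hol_\zeta$ on $A$. For $w\in W$, the map $\zeta w\colon\beta\mapsto\zeta(w\beta)$ is again a Yang--Baxter system, and
\begin{equation}\label{cocycle}
\hol_\zeta(gh)=\hol_\zeta(g)\hol_{\zeta\bar g}(h).
\end{equation}
In particular, $\hol_\zeta$ is a homomorphism on $P$.

Suppose that $\Psi\subseteq\Phi$ is the intersection of $\Phi$ with a subgroup of the root lattice. Replacing the values of $\zeta$ outside $\Psi$ by $1$ gives another Yang--Baxter system, since $\Psi$ never contains exactly two of $\alpha,\alpha+\beta,\beta$. We call it the \emph{truncation} of $\zeta$ to $\Psi$.

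\subsection{A faithful system in affine type $A$}
For the rest of this section, let $\Gamma=\widetilde A_{n-1}$ with $n\geq3$. We view the roots as the affine functions $x_i-x_j+k$ on $\bbR^n/\bbR(1,\dots,1)$, where $i\neq j$ and $k\in\bbZ$. The simple roots are $\alpha_i=x_i-x_{i+1}$ for $i<n$ and $\alpha_n=x_n-x_1+1$. Their sum is the constant function $1$.

\begin{proposition}\label{faithful}
There are $d\geq1$ and matrices $R_{ij}\in\GL_d(\bbC)$, for $1\leq i\neq j\leq n$, with the following properties.
\begin{enumerate}
\item For distinct indices, $R_{ij}R_{kl}=R_{kl}R_{ij}$ and $R_{ij}R_{ik}R_{jk}=R_{jk}R_{ik}R_{ij}$. Hence $\zeta(x_i-x_j+k)=R_{ij}$ defines a Yang--Baxter system.
\item If $g\in P$ and $\tr\hol_\zeta(g)=d$, then $g=1$. In particular, $\hol_\zeta$ is injective on $P$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the conventions of \cite[Section 2]{JK}. Let $V$ be the Verma module of $U_\sq(\mathfrak{sl}_2)$ with basis $v_0,v_1,\dots$, graded by $\deg v_j=j$, where
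\[
Kv_j=\sfs\sq^{-2j}v_j,\quad Ev_j=v_{j-1},\quad
F^{(k)}v_j=\genfrac{[}{]}{0pt}{}{j+k}{j}_{\sq}\prod_{i=0}^{k-1}(\sfs\sq^{-i-j}-\sfs^{-1}\sq^{i+j})\,v_{j+k}
\]
and $\Delta(E)=E\otimes K+1\otimes E$. The universal $R$-matrix gives braidings $V^{\otimes r}\otimes V\to V\otimes V^{\otimes r}$. For $p\in V^{\otimes r}$ of degree $e$, they are given by
\begin{equation}\label{braiding}
p\otimes v_j\longmapsto\sum_{k\geq0}\sq^{k(k-1)/2}\,\sfs^{-(e-k)-r(j+k)}\sq^{2(e-k)(j+k)}\,F^{(k)}v_j\otimes E^kp .
\end{equation}
Let $c$ be this map for $r=1$, and write $c_{ij}$ for $c$ acting on the tensor factors $i$ and $j$, in this order. The generators $b_1,\dots,b_n$ of the braid group on $n+1$ strands act on $V^{\otimes(n+1)}$ by the $c_{i,i+1}$. The product $b_1\cdots b_n$ acts by \eqref{braiding} with $r=n$.

Let $U$ be the kernel of $E$ in the degree two part of $V^{\otimes(n+1)}$. By \cite[Theorem 2]{JK}, $U$ is the Lawrence--Krammer--Bigelow representation with parameters $(\sfs^2,-\sq^{-2})$, up to the automorphism $b_i\mapsto b_i^{-1}$. By \cite{Bu}, it is unitary for suitable algebraically independent $\sq,\sfs\in\bbC$, which we now fix. It is then faithful \cite{Bi,Kr}.

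Put $\varrho=b_1\cdots b_{n-1}b_n^2$. The annular braid group $\langle b_1,\dots,b_{n-1},b_n^2\rangle$ is the semidirect product $A\rtimes\langle\varrho\rangle$, where $\sigma_i=b_i$ for $i<n$ and $\sigma_n=\varrho b_{n-1}\varrho^{-1}$, see \cite{KP}. Thus $U$ is a faithful unitary representation of $A$.

Write $x\in U$ as $\sum_{a=0}^2p_a\otimes v_a$. The condition $Ex=0$ reads $Ep_a=-\sfs^{-1}\sq^{2a}p_{a+1}$. So $x\mapsto p_0$ identifies $U$ with the degree two part $U'$ of $V^{\otimes n}$, compatibly with $b_1,\dots,b_{n-1}$. By \eqref{braiding},
\[
b_1\cdots b_n\,x=\sum_{a=0}^2\sfs^{a-2-na}\sq^{2a(2-a)}u_a\,v_a\otimes p_a,
\]
where $u_0=1$, $u_1=1-\sfs^{-1}(\sfs-\sfs^{-1})=\sfs^{-2}$ and
\[
u_2=1+\bigl(\sfs^{-2}\sq^3(\sfs-\sfs^{-1})-\sfs^{-1}\sq^2(\sq+\sq^{-1})\bigr)(\sfs\sq^{-1}-\sfs^{-1}\sq)=\sfs^{-4}\sq^4 .
\]
In other words,
\begin{equation}\label{rotation}
b_1\cdots b_n\,x=\sfs^{-2}\sum_a(\sfs^{-n-1}\sq^2)^a\,v_a\otimes p_a .
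\end{equation}
The component of $c(v_a\otimes v_j)$ in $v_0\otimes V$ is $\sfs^{-a}v_0\otimes v_a$ if $j=0$, and zero otherwise. Applying \eqref{rotation} to $b_nx$, we find that $\varrho$ acts on $U'$ by
\[
y\otimes v_a\longmapsto\sfs^{-2}z^a\,v_a\otimes y,\qquad y\in V^{\otimes(n-1)},\quad z=\sfs^{-n-2}\sq^2 .
\]

Choose an $n$-th root of $z$ and define $Yv_a=z^{a/n}v_a$. By the last formula, $\sigma_n$ acts on $U'$ as $Y_1^nc_{n1}Y_1^{-n}$, where $Y_1$ is $Y$ acting on the first factor. Put $c'=(1\otimes Y)c(1\otimes Y)^{-1}$ and note that $Y\otimes Y$ commutes with $c$. After conjugation by $Y\otimes Y^2\otimes\cdots\otimes Y^n$, the generator $\sigma_i$ therefore acts by $c'_{i,i+1}$ for every $i\in\bbZ/n\bbZ$.

Let $\Pi_{ij}$ exchange the factors $i$ and $j$, and let $R_{ij}$ be the restriction of $c'_{ij}\Pi_{ij}$ to $U'$. The braid relation for $c'$ gives (1). Moving all permutations to the right shows that $g\in A$ acts on $U'$ as $\hol_\zeta(g)$ times the permutation underlying $\bar g$. So $\hol_\zeta$ is a faithful unitary representation of $P$, and (2) follows with $d=\dim U'$.
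\end{proof}

\subsection{Contractions}\label{sec:contr}
Put $N=n!+1$ and let $C$ be the fundamental alcove. For $K\subsetneq S$, let $o_K\in\overline C$ be the point with $\alpha_s(o_K)=0$ for $s\in K$ and $\alpha_s(o_K)=1/|S\setminus K|$ otherwise. Then $(N-1)\beta(o_K)\in\bbZ$ for all $\beta$ in the root lattice. Define
\[
\Psi_K=\{\beta\in\Phi\mid (N-1)\beta(o_K)\in N\bbZ\},
\]
and let $\zeta_K$ be the truncation of $\zeta$ to $\Psi_K$. If $K'\subsetneq S$ and $\beta\in\Phi_{K'}$, then $|\beta(o_K)|\leq1$, so $\beta\in\Psi_K$ if and only if $\beta(o_K)=0$. Therefore
\begin{equation}\label{meet}
\Psi_K\cap\Phi_{K'}=\Phi_{K\cap K'}.
\end{equation}

\begin{proposition}\label{equation}
Let $K,K'\subsetneq S$ and $g\in P$. If
\[
\tr\bigl(\hol_\zeta(g)\hol_{\zeta_{K'}}(g)^{-1}\hol_{\zeta_{K\cap K'}}(g)\hol_{\zeta_K}(g)^{-1}\bigr)=d,
\]
then $g\in P_KP_{K'}$.
\end{proposition}

\begin{proof}
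A word representing an element of $P$ is the same as a closed gallery $C=C_0,\dots,C_l=C$ with a sign attached to each step. The root $\gamma_i$ is the one which is positive on $C_{i-1}$ and negative on $C_i$.

Consider the contraction $\phi_K(x)=o_K+(x-o_K)/N$. The map
\[
\beta\longmapsto N\beta\circ\phi_K=\beta+(N-1)\beta(o_K)
\]
is a bijection $\Phi\to\Psi_K$ which preserves linear parts. Hence $\phi_K$ maps every alcove into an alcove, and it maps $C$ into $C$. Two adjacent alcoves are mapped into adjacent alcoves if the roots separating them lie in $\Psi_K$, and into the same alcove otherwise.

After omitting repetitions, $\phi_K$ thus turns a closed signed gallery for $g$ into one whose $\zeta$-holonomy is $\hol_{\zeta_K}(g)$. By Proposition~\ref{faithful}, the element $\iota_K(g)\in P$ represented by the new gallery depends only on $g$. By the same proposition, the hypothesis means that
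\begin{equation}\label{fixed}
g=\iota_K(g)\,\iota_{K\cap K'}(g)^{-1}\,\iota_{K'}(g).
\end{equation}

Define the \emph{radius} of a gallery as the maximum of the distances between $\overline C_i$ and $\overline C$. The contractions send galleries of radius $r$ to galleries of radius at most $r/N$. By \eqref{fixed}, $g$ is therefore represented by galleries of arbitrarily small radius. The arrangement is locally finite, so $g$ is represented by a gallery of radius zero.

Apply $\phi_K$ to such a gallery. The closure of each resulting alcove contains a point of $\phi_K(\overline C)$. This point lies in $\overline C$ and every $\alpha_s$ with $s\notin K$ is positive on it, so its stabiliser is contained in $W_K$. All resulting alcoves thus lie in $W_KC$, which gives $\iota_K(g)\in P_K$. The same holds for $K'$ and $K\cap K'$, and \eqref{fixed} finishes the proof.
\end{proof}

\section{Admissible Artin groups}\label{sec:main}

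Let $\Gamma$ be an arbitrary finite Coxeter graph again. The next two subsections prove the following local statement.

\begin{proposition}\label{local}
Let $J\subseteq S$ span a subgraph of one of the types in \eqref{types}, and let $L,L'\subseteq S$. Put $K=J\cap L$ and $K'=J\cap L'$. There is $f\in\F(L,L')$ such that, for $g\in P_J$ and $h\in P_{S\setminus J}$, the equality $f(gh)=0$ implies $g\in P_KP_{K'}$.
\end{proposition}

If $K=J$ or $K'=J$, we can take $f=0$. So assume that $K,K'\subsetneq J$.

\subsection{The simply laced case}\label{sec:sl}
Suppose that all labels of $\Gamma$ are $2$ or $3$, so that $J$ is a path or a cycle. If $J$ is a cycle, put $\widehat J=J$. Otherwise, embed $J$ as a proper full subgraph in an abstract cycle $\widehat J$. Let $N\geq7$, $\zeta$ and $\zeta_X$, for $X\subsetneq\widehat J$, be the data attached to $\widehat J$ in Section~\ref{sec:YB}.

Let $Q$ be the root lattice of $\Gamma$. Call $\beta\in\Phi$ \emph{active} if $\beta\equiv\beta^\flat$ modulo $NQ$ for some $\beta^\flat\in\Phi_J$. The linear part of $\beta^\flat$, and whether it lies in $\Psi_X$, depend only on $\beta$. For $\theta=\zeta$ or $\theta=\zeta_X$, we can therefore extend $\theta$ from $\Phi_J$ to $\Phi$ by
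\[
\theta(\beta)=\begin{cases}\theta(\beta^\flat)&\text{if $\beta$ is active,}\\ 1&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{extension}
\begin{enumerate}
\item These extensions are Yang--Baxter systems for $\Gamma$.
\item No root of $\Phi_{S\setminus J}$ is active.
\item On $\Phi_L$, we have $\zeta=\zeta_K$ and $\zeta_{K'}=\zeta_{K\cap K'}$. On $\Phi_{L'}$, we have $\zeta=\zeta_{K'}$ and $\zeta_K=\zeta_{K\cap K'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Inner products in $\Phi_J$ lie between $-2$ and $2$. So if $\alpha,\beta$ are active and $|(\alpha,\beta)|\leq1$, then $(\alpha^\flat,\beta^\flat)=(\alpha,\beta)$. If this number is $0$, the linear parts of $\alpha^\flat$ and $\beta^\flat$ involve disjoint pairs of indices. This gives the commutation relations.

Now let $\alpha,\beta\in\Phi$ with $(\alpha,\beta)=-1$. If at most one of $\alpha,\alpha+\beta,\beta$ is active, the relation is trivial. If two are active, then so is the third, being congruent to a sum or difference which lies in $\Phi_J$. Up to exchanging $\alpha$ and $\beta$, the three linear parts are $x_i-x_j$, $x_i-x_k$ and $x_j-x_k$. The relation for $\zeta$ holds by Proposition~\ref{faithful}(1), and it passes to the truncations. This proves (1).

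Let $X\subseteq S$ with $J\not\subseteq X$, and let $\beta\in\Phi_X$ be active. We claim that we can choose $\beta^\flat\in\Phi_{J\cap X}$. The coefficients of $\beta^\flat$ at $J\setminus X$ are divisible by $N$. If $J$ is a cycle, we subtract a multiple of $N\sum_{s\in J}\alpha_s$ to make one of them zero. In either case, $\beta^\flat$ now lies in a parabolic subsystem of finite type $A$. So all its coefficients are $0$ or $\pm1$, and the claim follows.

Taking $X=S\setminus J$ gives (2). Taking $X=L$ or $X=L'$ and using \eqref{meet} gives (3).
\end{proof}

Let $W(N)$ be the kernel of the action of $W$ on $Q/NQ$. It has finite index and preserves all our systems. For $w\in W_L$ and $g\in A$, put
\[
Z_w(g)=\hol_{\zeta w}(g)\hol_{\zeta_{K'}w}(g)^{-1}\hol_{\zeta_{K\cap K'}w}(g)\hol_{\zeta_Kw}(g)^{-1}
\]
and
\[
f_w(g)=\begin{cases}\tr Z_w(g)-d&\text{if }w\bar g\in W(N)W_{L'},\\ 0&\text{otherwise.}\end{cases}
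\]
The function $f_w$ vanishes at $1$ and depends only on the image of $w$ in the finite group $G=W_L/(W_L\cap W(N))$. It is representative by \eqref{cocycle}, because each system has finitely many $W$-translates.

Let $a\in A_L$. By \eqref{cocycle} and Lemma~\ref{extension}(3), $Z_w(ag)$ is the conjugate of $Z_{w\bar a}(g)$ by $\hol_{\zeta w}(a)$. Hence $f_w(ag)=f_{w\bar a}(g)$.

Let $b\in A_{L'}$ and suppose that $w\bar g\in W(N)W_{L'}$. By Lemma~\ref{extension}(3), the holonomies of $b$ for $\zeta w\bar g$ and $\zeta_{K'}w\bar g$ agree, as do those for $\zeta_{K\cap K'}w\bar g$ and $\zeta_Kw\bar g$. Thus $Z_w(gb)=Z_w(g)$. It follows that $f_w(gb)=f_w(g)$ for all $g\in A$.

The power sums $\sum_{w\in G}f_w^k$, for $1\leq k\leq|G|$, therefore lie in $\F(L,L')$. Let $f\in\F(L,L')$ cut out their common zero set. By Newton's identities, every $f_w$ vanishes on this set.

Suppose that $f(gh)=0$ with $g\in P_J$ and $h\in P_{S\setminus J}$. By Lemma~\ref{extension}(2), $\tr Z_1(g)=\tr Z_1(gh)=d$. Proposition~\ref{equation} gives $g\in P_KP_{K'}$ in $A[\widehat J]$, hence in its subgroup $A_J$. This proves Proposition~\ref{local} in the simply laced case.

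\subsection{Unfolding}
For arbitrary labels, we use the foldings of Crisp \cite{Cr} and Crisp--Paris \cite{CP}. Let $p\colon\widetilde J\to J$ be the standard unfolding
\[
A_{2n-1}\to B_n,\qquad A_{m-1}\to I_2(m),\qquad \widetilde A_{2n-1}\to\widetilde C_n,
\]
or the identity if $J$ is simply laced. The homomorphism $\psi\colon A_J\to A[\widetilde J]$ with $\psi(\sigma_s)=\prod_{p(x)=s}\sigma_x$ is injective, by \cite{Cr} in spherical type and by \cite[Section 5]{Di2} in type $\widetilde C_n$. We also write $\psi$ for the induced map of Coxeter groups. For $X\subseteq J$, let $\widetilde X$ be its preimage in $\widetilde J$.

\begin{lemma}\label{fold}
If $g\in P_J$ and $\psi(g)\in P_{\widetilde K}P_{\widetilde K'}$, then $g\in P_KP_{K'}$.
\end{lemma}

\begin{proof}
Define a linear map $r$ by $r(\alpha_x)=c_x\alpha_{p(x)}$. In type $I_2(m)$, take $c_x=\sin(j\pi/m)$ for the $j$-th vertex of the path. In the other types, take $c_x=\sqrt2$ or $c_x=1$, according as the fibre containing $x$ has one or two elements. One checks on generators that $r(\psi(w)v)=w\,r(v)$.

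It follows that the roots $\psi(w)\alpha_x$ with $p(x)=s$ are precisely the roots which $r$ maps to positive multiples of $w\alpha_s$. Consequently, applying $\psi$ to a word replaces each root $\gamma$ of its root sequence by a set of orthogonal roots which depends only on $\gamma$. This set lies in $\Phi_{\widetilde X}$ if $\gamma\in\Phi_X$, and is disjoint from $\Phi_{\widetilde X}$ otherwise.

Fix a word for $g$ and let $X\subseteq J$. As in \cite{ChP}, the subsequence of its roots lying in $\Phi_X$, with their signs, is the root sequence of a word for an element $g_X\in P_X$. Indeed, write $w=uw'$ with $u\in W_X$ and $w'$ shortest in $W_Xw$. By Deodhar's lemma, passing from $w$ to $ws$ leaves $u$ unchanged if $w\alpha_s\notin\Phi_X$. Otherwise it replaces $u$ by $ut$, where $t\in X$ and $u\alpha_t=w\alpha_s$.

Let $\hol$ be the holonomy on $P_{\widetilde J}$ from Proposition~\ref{faithful}, and let $\hol^X$ be the holonomy of the truncation to $\Phi_{\widetilde X}$. By the above, $\hol^X(\psi(g))=\hol(\psi(g_X))$. On $P_{\widetilde K}$, we have $\hol^K=\hol$ and $\hol^{K'}=\hol^{K\cap K'}$, and symmetrically on $P_{\widetilde K'}$. So every $y\in P_{\widetilde K}P_{\widetilde K'}$ satisfies
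\[
\hol(y)=\hol^K(y)\hol^{K\cap K'}(y)^{-1}\hol^{K'}(y).
\]
Take $y=\psi(g)$. Since $\hol$ and $\psi$ are injective, we get $g=g_Kg_{K\cap K'}^{-1}g_{K'}$.
\end{proof}

We now extend the unfolding to all of $\Gamma$. Choose $k\geq2$ divisible by $m_{st}-1$ whenever $3\leq m_{st}<\infty$. Put $\widetilde S=S\times\{1,\dots,k\}$ and embed $\widetilde J$ in $\widetilde S$ over $J$.

If $3\leq m_{st}<\infty$, join the fibres over $s$ and $t$ by a bipartite graph which is a disjoint union of paths of type $A_{m_{st}-1}$ and covers both fibres. This is possible because two such paths, placed with opposite bipartitions, use $m_{st}-1$ vertices of each fibre. For $s,t\in J$, we arrange that the paths of $\widetilde J$ over $\{s,t\}$ are among these paths. We draw no other edges.

The resulting graph $\widetilde\Gamma$ is simply laced, and $\widetilde J$ is a connected component of its full subgraph over $J$. The assignment $\sigma_s\mapsto\prod_i\sigma_{(s,i)}$ defines a homomorphism $\varphi\colon A\to A[\widetilde\Gamma]$. Indeed, on each path both sides of the braid relation become the Garside element, see \cite{Cr,CP}.

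Let $\widetilde f$ be the function given by Section~\ref{sec:sl} for $\widetilde\Gamma$, the subset $\widetilde J$ and the preimages of $L$ and $L'$ in $\widetilde S$. Then $f=\widetilde f\circ\varphi$ lies in $\F(L,L')$. For $g\in P_J$ and $h\in P_{S\setminus J}$, we have $\varphi(gh)\in\psi(g)P_{\widetilde S\setminus\widetilde J}$. So $f(gh)=0$ implies $\psi(g)\in P_{\widetilde K}P_{\widetilde K'}$, and Lemma~\ref{fold} completes the proof of Proposition~\ref{local}.

\subsection{Linearity}

\begin{theorem}\label{main}
Let $\Gamma$ be admissible. For all $L,L'\subseteq S$, the product $A_LA_{L'}$ is the zero set of an element of $\F(L,L')$. In particular, $A[\Gamma]$ has a faithful finite dimensional complex representation.
\end{theorem}

\begin{proof}
Let $J\subseteq S$ be free of infinity, with connected components $J_1,\dots,J_c$. Given $L,L'$, consider the function from Lemma~\ref{coxeter} and the functions from Proposition~\ref{local} for $J_1,\dots,J_c$. Let $g\in A_J$ be a common zero.

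By Lemma~\ref{coxeter}, we can make $g$ pure by multiplying it on the left by an element of $A_{J\cap L}$ and on the right by an element of $A_{J\cap L'}$. It remains a common zero. Now $g\in P_{J_1}\times\cdots\times P_{J_c}$, and Proposition~\ref{local}, applied to each factor, gives $g\in A_{J\cap L}A_{J\cap L'}$. By Lemma~\ref{basic}(2), $J$ is detected.

By Proposition~\ref{bending} and induction on cardinality, every subset of $S$ is detected. For $S$ itself, this is the first assertion. For $L=L'=\emptyset$, we obtain a matrix coefficient which vanishes only at $1$. The underlying representation is faithful.
\end{proof}

\begin{corollary}
If $\Gamma$ is admissible, then each $A_LA_{L'}$ is closed in the profinite topology of $A[\Gamma]$.
\end{corollary}

\begin{proof}
Let $f=\lambda\rho\mu$ cut out $A_LA_{L'}$, and let $f(g)\neq0$. The data $\lambda,\rho,\mu$ are defined over a finitely generated subring of $\bbC$. Reduction modulo a maximal ideal not containing $f(g)$ gives a finite quotient of $A$ which separates $g$ from $A_LA_{L'}$.
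\end{proof}

\section{Virtual Artin groups}\label{sec:virtual}

Let $\widehat\Gamma$ be the Coxeter graph with vertex set $\Phi$ and the following labels. For $\beta\neq\gamma$, put $\widehat m_{\beta\gamma}=m_{st}$ if $(\beta,\gamma)=(w\alpha_s,w\alpha_t)$ for some $w\in W$ and $s,t\in S$, and $\widehat m_{\beta\gamma}=\infty$ otherwise. By \cite[Proposition 2.1 and Theorem 2.3]{BPT}, the virtual Artin group of $\Gamma$ is
\[
\VA[\Gamma]=A[\widehat\Gamma]\rtimes W,
\]
where $W$ permutes the generators of $A[\widehat\Gamma]$ as it permutes the roots.

\begin{lemma}\label{hat}
If $\Gamma$ has one of the types in \eqref{types}, then every finite full subgraph of $\widehat\Gamma$ is admissible.
\end{lemma}

\begin{proof}
Let $X\subseteq\Phi$ be finite, connected and free of infinity. In type $I_2(m)$, the roots in $X$ lie in a plane and form pairwise angles $\pi-\pi/m$. So $|X|\leq2$, or $m=3$ and $X$ has type $\widetilde A_2$.

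In the other types, the linear part of a root is a positive multiple of one signed coordinate $\pm x_i$, or of a sum of two. Two distinct roots of $X$ have non-positive inner product. If they shared a signed coordinate $y$, their linear parts would thus be multiples of $y+z$ and $y-z$. This happens only in types $B_n$ and $\widetilde C_n$. There, the span of two such roots contains a root with linear part proportional to $y$, so their label is $\infty$ rather than $2$.

Each signed coordinate therefore occurs in at most one root of $X$. Two roots can be joined only if one involves some $y$ and the other involves $-y$. Hence a root involving $k$ coordinates has at most $k$ neighbours. An edge has label $4$ if one of its ends involves a single coordinate, and label $3$ otherwise. So $X$ has type $A$, $B$, $\widetilde A$ or $\widetilde C$.
\end{proof}

\begin{theorem}\label{virtual}
If $\Gamma$ has type $B_n$, $I_2(m)$, $\widetilde A_n$ or $\widetilde C_n$, with $n\geq2$ and $3\leq m<\infty$, then $\VA[\Gamma]$ is linear over $\bbC$.
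\end{theorem}

\begin{proof}
Linearity passes to overgroups of finite index. If $W$ is finite, the claim thus follows from Lemma~\ref{hat} and Theorem~\ref{main}.

Let $W$ be affine, with translation subgroup $T$. Let $\mathcal D$ be the finite set of parallel classes of walls, which we call directions. For $\ell\in\mathcal D$, let $T_\ell\subset T$ be the subgroup fixing the roots of direction $\ell$. The group $\Lambda=\bigcap_{\ell\neq\ell'}T_\ell T_{\ell'}$ has finite index in $W$. If $\beta,\gamma$ have different directions and $\lambda\in\Lambda$, then the pair $(\beta,\lambda\gamma)$ is a $T$-translate of $(\beta,\gamma)$, so $\widehat m_{\beta,\lambda\gamma}=\widehat m_{\beta\gamma}$. Distinct roots with the same direction have label $\infty$.

Let $t_\ell$ act as a generator of $\Lambda/(\Lambda\cap T_\ell)\cong\bbZ$ on the roots of direction $\ell$, and trivially on all other roots. By the above, the $t_\ell$ generate a group $\bbZ^{\mathcal D}$ of automorphisms of $\widehat\Gamma$, which contains $\Lambda$. It suffices to show that $A[\widehat\Gamma]\rtimes\bbZ^{\mathcal D}$ is linear.

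The group $\bbZ^{\mathcal D}$ has finitely many orbits on $\Phi$. Choose a set $\Phi_0$ of representatives. The stabiliser of a root of direction $\ell$ is generated by the $t_{\ell'}$ with $\ell'\neq\ell$, and $\bbZ^{\mathcal D}$ acts transitively on the product of any two orbits with different directions.

It follows that $A[\widehat\Gamma]\rtimes\bbZ^{\mathcal D}$ is the Artin group on the finite vertex set $\Phi_0\sqcup\{t_\ell\mid\ell\in\mathcal D\}$, with the following labels:
\begin{itemize}
\item $\widehat m_{\beta\gamma}$ between $\beta,\gamma\in\Phi_0$;
\item $\infty$ between $t_\ell$ and each root of direction $\ell$;
\item $2$ in all other cases.
\end{itemize}
A connected free of infinity subgraph is either a single $t_\ell$ or contained in $\Phi_0$. So this graph is admissible by Lemma~\ref{hat}, and Theorem~\ref{main} applies.
\end{proof}

\end{document}
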